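\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ind}{{\bf 1}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\msc}{m_{\rm sc}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Overcrowding and level repulsion for Wigner matrices down to exponentially small scales}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate the probability that a real symmetric $N\times N$ Wigner matrix has at least $n$ eigenvalues in a bulk interval of $\lambda/2\pi$ mean spacings. The entries may have any sub-Gaussian law, including random signs. For all $n$ and $\lambda$ the probability is at most $(C\lambda/n)^{n(n+1)/2}+Ce^{-cN}$, and we prove a matching lower bound for $n\le N^c$. For fixed $n$ it agrees with the corresponding probability for the $\textup{Sine}_1$ process up to a factor $1+o(1)$, even when $\lambda$ is exponentially small in $N$. We also obtain the optimal small-gap bound for each individual gap in the bulk.
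\end{abstract}

\section{Introduction}

Let $\zeta$ be a real random variable with mean $0$ and variance $1$, such that $\EE e^{c\zeta^2}<\infty$ for some $c>0$. Let $M$ be the symmetric $N\times N$ matrix whose entries on and above the diagonal are independent copies of $\zeta$. We write $\lambda_1\le\dots\le\lambda_N$ for the eigenvalues of the Wigner matrix $H=M/\sqrt N$. No smoothness is assumed, and the main example is $\zeta=\pm1$.

Fix $\kappa>0$ and an energy $|E|\le 2-\kappa$. Let $\cN(\lambda)$ be the number of eigenvalues in the closed interval with center $E$ and length $\lambda/(N\sqrt{4-E^2})$. Let $N_\beta(\lambda)$ be the number of points in $[0,\lambda]$ of the $\textup{Sine}_\beta$ process of density $1/2\pi$ \cite{VV}. By fixed energy universality \cite{BEYY}, $\cN(\lambda)$ converges in law to $N_1(\lambda)$ for each fixed $\lambda$. Holcomb and Valk\'o \cite{HV} showed that for bounded $\lambda$
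\[
\log \PP(N_\beta(\lambda)\ge n)=-\tfrac\beta2n^2\log\tfrac n\lambda+O\big(n^2+n\log(n+1)\log\tfrac n\lambda\big),
\]
and they pointed to the corresponding problem for finite Wigner matrices. Convergence in law gives no information about such rare events, and for discrete entries it is not even clear that they occur.

Our main results determine their probability. Throughout, $d=n(n+1)/2$, and $c,C$ are positive constants that depend only on $\zeta$ and $\kappa$ unless stated otherwise.

\begin{theorem}\label{thm:main}
For all $N,n\ge1$ and $\lambda>0$,
\begin{equation}\label{upper}
\PP(\cN(\lambda)\ge n)\le (C\lambda/n)^{d}+Ce^{-cN}.
\end{equation}
If $N\ge C$, $n\le N^c$ and $ne^{-cN/n^2}\le\lambda\le n$, then
\begin{equation}\label{lower}
\PP(\cN(\lambda)\ge n)\ge (c\lambda/n)^{d}.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:exact}
Fix $E$, $n$ and $\lambda_0>0$. As $N\to\infty$,
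\[
\frac{\PP(\cN(\lambda)\ge n)}{\PP(N_1(\lambda)\ge n)}\longrightarrow1\qquad\text{uniformly for } e^{-cN/n^2}\le\lambda\le\lambda_0 .
\]
Suppose in addition that $\lambda\to0$ in this range, and condition on $\cN(\lambda)\ge n$. Then the eigenvalues in the interval, rescaled to $[-1,1]$, converge in law to $n$ points with joint density proportional to $\prod_{i<j}|y_i-y_j|$.
\end{theorem}

\begin{theorem}\label{thm:gaps}
Fix $k\ge1$. There are $c_k,C_k>0$, depending also on $\zeta$ and $\kappa$, such that for $\kappa N\le i\le(1-\kappa)N-k$ and all $\eps>0$,
\[
\PP(\lambda_{i+k}-\lambda_i\le\eps/N)\le C_k\,\eps^{k(k+3)/2}+C_ke^{-c_kN}.
\]
\end{theorem}

The exponent in Theorem \ref{thm:gaps} is that of the GOE. In particular, a bulk gap of a random sign matrix is smaller than $\eps/N$ with probability $O(\eps^2+e^{-cN})$. The case $n=1$, $E=0$ of Theorem \ref{thm:exact} gives the asymptotics of the least singular value:
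\begin{equation}\label{lsv}
\PP\big(s_{\min}(M)\le\eps/\sqrt N\big)=\big(\tfrac2\pi+o(1)\big)\eps\qquad\text{if } \eps\to0,\ \eps\ge e^{-cN}.
\end{equation}
A random sign matrix has $n+1$ equal rows with probability at least $2^{-nN}$. So the additive term in (\ref{upper}) cannot be dropped, and for fixed $n$ the range of $\lambda$ in Theorem \ref{thm:exact} is optimal up to the constant in the exponent. We do not know whether the additive term can be reduced to $Ce^{-cnN}$, and we do not expect the condition $n\le N^c$ in (\ref{lower}) to be sharp.

Level repulsion bounds for Wigner matrices go back to Erd\H os, Schlein and Yau \cite{ESY}, who found the optimal power of $\lambda$ for fixed $n$ and Hermitian matrices with smooth entries. Appendix B of \cite{BEYY} gives the power $\lambda^d$, with the loss of a power of $N$, for symmetric matrices with a Gaussian component. The bound (\ref{upper}) has the same form as Szarek's estimate \cite{Sz} for the singular values of Gaussian matrices.

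For discrete entries the closest results are the following. Nguyen \cite{N} proved the upper bounds $C_n\lambda^{n(n-1)/2}+e^{-N^c}$ and, for each $\gamma>0$ and large $n$, $(C_\gamma\lambda/n)^{(1-\gamma)n^2/2}+e^{-N^c}$. Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS} proved (\ref{upper}) for $n=1$ and $E=0$. They also proved Theorem \ref{thm:gaps} with the exponent $k$ in place of $k(k+3)/2$, following work of Nguyen, Tao and Vu \cite{NTV}. The bounds of Nguyen and the gap bound of \cite{CJMS} also hold near the spectral edge, which we do not treat. For matrices with i.i.d.\ entries and no symmetry, the analogue of (\ref{lsv}) is due to Sah, Sahasrabudhe and Sawhney \cite{SSS}. Universality theorems (see \cite{BH} for a recent approach) have additive errors that are far larger than the probabilities considered here. We are not aware of earlier lower bounds or asymptotics at these scales for discrete symmetric matrices.

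\bigskip

Our arguments are built on a Schur complement. Put $A=N(H-E)$, with eigenvalues $x_k$ and orthonormal eigenvectors $u_k$. Let $\cE_r$ be the event that at least $n$ of the $x_k$ lie in $[-r,r]$. This is the event $\cN(\lambda)\ge n$ when $r=\lambda/(2\sqrt{4-E^2})$.

Fix a set $T$ of $n$ indices. Let $A'$ be $A$ with the rows and columns in $T$ deleted, with eigenvalues $\mu_j$ and orthonormal eigenvectors $v_j$. Let $X$ be the block of $M$ with rows outside $T$ and columns in $T$. We write $\PP_X,\EE_X$ for integration over $X$ alone. Set $G(z)=(A'-z)^{-1}$, $\xi_j=X^{\top}v_j\in\R^n$, and
\begin{equation}\label{defS}
S(z)=\frac{M_{TT}}{\sqrt N}-E-\frac zN-X^\top G(z)X,\qquad X^\top G(z)X=\sum_j\frac{\xi_j\xi_j^\top}{\mu_j-z}.
\end{equation}
We abbreviate $S=S(0)$ and $G=G(0)$. For real $x$, the matrix $S(x)$ is the matrix $S$ at the energy $E+x/N$. If $g_k\in\R^n$ is the restriction of $\sqrt N u_k$ to $T$, then Schur's formula reads
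\begin{equation}\label{schur}
S(z)^{-1}=\sum_k\frac{g_kg_k^\top}{x_k-z}.
\end{equation}
Overcrowding should force all $d$ free entries of $S$ to be small. The next lemma makes this precise, at the price of moving the energy inside the interval. We write $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ for the operator, Hilbert--Schmidt and trace norms.

\begin{lemma}\label{lem:avg}
Suppose that $n$ of the $x_k$ lie in $[-r,r]$. Let $g$ be the matrix whose columns are the corresponding $g_k$, and suppose that $Q=gg^\top$ is invertible. Put $W(z)=Q^{1/2}S(z)Q^{1/2}/(2r)$. Then $\det(1+W(x)^2)\le e^{20n}$ for at least three quarters of the points $x\in[-r,r]$.
\end{lemma}

\begin{proof}
By (\ref{schur}) we have $\im (W(ir)^{-1})\ge 1$, and hence $\|W(ir)\|\le1$. In the upper half-plane $\im W<0$, so the rational function $\det(W-i)$ has no zeros or poles there. The logarithm of its modulus is therefore the Poisson integral of its boundary values:
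\[
\int_\R\log\det(1+W(x)^2)\frac{r\,dx}{\pi(x^2+r^2)}=2\log|\det(W(ir)-i)|\le 2n\log2 .
\]
The integrand is nonnegative. Its average over $[-r,r]$, without the kernel, is thus at most $2\pi n\log 2<5n$. Now apply Markov's inequality.
\end{proof}

This is a matrix version of a classical averaging argument for Herglotz functions; see \cite{AW}. The usual reduction to the distance between a column and a subspace, used in \cite{V,N,CJMS}, normalizes $S$ by a random quantity that depends on $X$ and can be very large. Lemma \ref{lem:avg} avoids that normalization.

In the next section we bound the characteristic function of $S$ up to exponentially large frequencies. The arithmetic input for this is a theorem of \cite{CJMS}. The bound shows that $S$ behaves as if it had a smooth density, and the remaining sections deduce the three theorems from it. We may always assume that $N$ is large, and we use estimates at nearby energies with $\kappa/2$ in place of $\kappa$ without comment.

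\section{Characteristic function estimates}

We identify the symmetric $n\times n$ matrices, with the norm $\|\cdot\|_2$, with $\R^d$. The eigenvalues of such a matrix $\Theta$ are denoted by $\theta_1,\dots,\theta_n$. Lebesgue measure induces the density $n^{-d/2}e^{O(n^2)}\prod_{a<b}|\theta_a-\theta_b|$ on the eigenvalues. Since $|x-y|^2\le(1+x^2)(1+y^2)$, it follows that for $K\ge1$ and $L\ge0$
\begin{gather}
\vol\{s:\det(1+s^2)\le K^n\}\le (C_K/\sqrt n)^d,\label{vol1}\\
\int e^{-c\sum_a(|\theta_a|-L)_+}\,d\Theta\le \big(C(L+n)/\sqrt n\big)^d.\label{vol2}
\end{gather}
For (\ref{vol2}), first rescale by $L+n$. We also have $\vol\{\|s\|\le1\}\ge(c/\sqrt n)^d$, because this ball contains half of a centered cube of side $c/\sqrt n$.

A \emph{weight} is a function $w(X)=\int e^{i\Tr Z^\top X}\varpi(dZ)$, where $\varpi$ is a finite complex measure that may depend on $A'$. We write $\|w\|_*$ for the total variation of $\varpi$. This norm is submultiplicative. If $q$ is a nonnegative quadratic form, then $e^{-q(X-X_0)}$ is a weight of norm $1$.

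\begin{proposition}\label{prop:fourier}
There is $c_0>0$ with the following property. Let $n\le\sqrt N$, and let $\cG$ be the event that $A'$ is invertible and $\|G\|\le e^{c_0N}$. There are nonnegative random variables $L$ and $R(\Theta)$, determined by $A'$, such that on $\cG$, for every weight $w$,
\begin{equation}\label{fourier}
\big|\EE_X[w\,e^{i\Tr\Theta S}]\big|\le C\|w\|_*\Big(e^{-c\sum_a(|\theta_a|-L)_+}+R(\Theta)\Big).
\end{equation}
Moreover $\PP(L>Cn+t)\le Ce^{-ct^2}$ for $t\ge0$. We have $\EE R(\Theta)\le Ce^{-cN}$ if $\|\Theta\|\le e^{c_0N}$, and $R(\Theta)=1$ otherwise.
\end{proposition}

The proof has two ingredients. There must be enough eigenvalues near $E$, and the vectors $Gy$ must have no arithmetic structure.

\subsection{The number of eigenvalues near $E$}

Let $m(z)=N^{-1}\Tr(H-z)^{-1}$, and let $\msc$ be the Stieltjes transform of the semicircle law. The roots of $m^2+zm+1$ are $\msc$ and $1/\msc$. Choose $\eps_0>0$ so that $\im\msc\ge2\eps_0$ and $\im(1/\msc)\le-2\eps_0$ whenever $|\operatorname{Re}z|\le2-\kappa$ and $0<\im z\le1$.

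Let $t_*=t_*(E)$ be the largest $t\in\{1,2,4,\dots\}$ with $t\le N$ such that $|m-\msc|>\eps_0$ at $E+it/N$. Put $t_*=1$ if there is no such $t$. Since $m(E+it/N)=\sum_k(x_k-it)^{-1}$, a dyadic decomposition gives
\begin{equation}\label{count}
ct\le\#\{k:|x_k|\le t\}\le Ct,\qquad |m(E+it/N)|\le C\qquad\text{for } Ct_*\le t\le N.
\end{equation}
Tail bounds for $t_*$ are a form of the local semicircle law \cite{ESY,CMS}. We need a Gaussian tail at every scale, so we include a proof.

\begin{lemma}\label{lem:local}
We have $\PP(t_*=t)\le Ce^{-ct^2}$.
\end{lemma}

\begin{proof}
We may assume that $t$ is large. Let $z_j=E+i2^jt/N$ for $0\le j\le j_*$, where $j_*$ is the last index with $\im z_j\le1$. On the event $t_*=t$ we have
\[
|m(z_j)|\le C_1,\qquad \im(z_j+m(z_j))\ge c_1\qquad (0\le j\le j_*).
\]
For $j\ge1$ this follows from the definition of $t_*$. For $j=0$ it follows because $\eta|m(E+i\eta)|$ is nondecreasing and $\eta^{-1}\im m(E+i\eta)$ is nonincreasing in $\eta$, or from $\im z_0>1/2$ if $j_*=0$.

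Let $H^U$ be $H$ with the indices in $U$ deleted. Let $\Gamma^U$ be its resolvent, and put $m^U=N^{-1}\Tr\Gamma^U$. Fix a small $\delta>0$ and put $q=\lfloor\delta t\rfloor$. Deleting one index changes the trace of the resolvent by at most $1/\im z$, so $|m^U(z_j)-m(z_j)|\le2\delta$ for $|U|\le q+1$. For $i\notin U$ and $U'=U\cup\{i\}$, Schur's formula gives
\[
1/\Gamma^U_{ii}(z_j)=-z_j-m^{U'}(z_j)+\Delta_j .
\]
Here $\Delta_j$ is $H_{ii}$ minus a centered quadratic form in the $i$th row of $M$, with matrix $\Gamma^{U'}(z_j)/N$. Define
\[
\omega(U,i)=\sum_{j=0}^{j_*}2^j\,\ind\{|m^{U'}(z_j)|\le2C_1,\ |\Delta_j|>\delta\}.
\]
The Hanson--Wright inequality \cite{RV} and the identity $\|\Gamma^{U'}\|_2^2=N\im m^{U'}/\im z$ give
\begin{equation}\label{omega}
\EE[\omega(U,i)\mid H^{U'}]\le C\sum_j2^je^{-c2^jt}\le Ce^{-ct}.
\end{equation}

Suppose that $t_*=t$ and $|U|\le q$. If $\omega(U,i)=0$, then $(z_0+m^U(z_0))\Gamma^U_{ii}(z_0)=-1+O(\delta)$. Otherwise let $j$ be the largest index that contributes to $\omega(U,i)$. Then either $j=j_*$ or $|\Gamma^U_{ii}(z_{j+1})|\le C$. In both cases $|\Gamma^U_{ii}(z_0)|\le C2^j\le C\omega(U,i)$, because $\eta|\Gamma^U_{ii}(E+i\eta)|$ is nondecreasing and at most $1$. Averaging over $i$ gives
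\[
|1+z_0m^U(z_0)+m^U(z_0)^2|\le C\delta+\frac CN\sum_{i\notin U}\omega(U,i),
\]
with $C$ independent of $\delta$. The left side is at least $\eps_0^2$, since $m^U(z_0)$ is far from both roots. So $N^{-1}\sum_i\omega(U,i)\ge c_2>0$ if $\delta$ is small.

It follows that on the event $t_*=t$ the sum over distinct indices
\begin{equation}\label{Sigma}
\Sigma=N^{-q}\sum_{i_1,\dots,i_q}\ \prod_{l=1}^q\omega(\{i_1,\dots,i_{l-1}\},i_l)
\end{equation}
is at least $c_2^q$. Conditioning successively on $H^{\{i_1\}},H^{\{i_1,i_2\}},\dots$ and using (\ref{omega}) gives $\EE\Sigma\le(Ce^{-ct})^q$. Markov's inequality completes the proof.
\end{proof}

Let $\cN'(t)=\#\{j:|\mu_j|\le t\}$, and define $L=\sup_{0\le t\le N}(t-\cN'(t)/c_*)$ for a small constant $c_*$. By (\ref{count}) and interlacing,
\begin{equation}\label{defL}
\cN'(t)\ge c_*(\min(t,N)-L)_+,\qquad L\le C(t_*+n).
\end{equation}
Thus $L$ has the tail claimed in Proposition \ref{prop:fourier}.

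\subsection{Proof of Proposition \ref{prop:fourier}}

Fix $\gamma\in(0,1)$. Call a unit vector $v\in\R^N$ \emph{unstructured} if
\[
\dist(hv,\Z^N)\ge\gamma\min(h,\sqrt N)\qquad\text{for all } 0<h\le e^{\gamma N}.
\]
We use the master quasi-randomness theorem of \cite[Section 4]{CJMS}. It is stated there for the least common denominator of all large subvectors of $v$. We need it only for $v$ itself.

\begin{theorem}[\cite{CJMS}]\label{thm:cjms}
If $\gamma=\gamma(\zeta)>0$ is small enough, then for each fixed unit vector $y$ the following holds with probability at least $1-2e^{-\gamma N}$. Every unit vector $v$ that satisfies $Mv=sv+ty$ for some $s,t\in[-4\sqrt N,4\sqrt N]$ is unstructured.
\end{theorem}

We record two consequences. First, fix $y$ and $|s|\le2\sqrt N$. Outside an event of probability $Ce^{-cN}$, if $M-s$ is invertible then the unit vector in the direction of $(M-s)^{-1}y$ is unstructured. Indeed, the corresponding $t$ satisfies
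\[
|t|=\|(M-s)^{-1}y\|^{-1}\le\|(M-s)y\|\le \|My\|+2\sqrt N ,
\]
and $\PP(\|My\|>2\sqrt N)\le2e^{-cN}$ by the Hanson--Wright inequality.

Second, if $v$ is unstructured and $|J|\le\gamma^4N/4$, then
\begin{equation}\label{subvector}
\dist(hv_{J^c},\Z^{J^c})^2\ge c\min(h^2,N)\qquad\text{for } 0<h\le e^{\gamma N}.
\end{equation}
For $h^2\ge\gamma^2N/8$ this holds because deleting $J$ lowers the squared distance by at most $|J|/4$. For smaller $h$, note that the definition with $h=\sqrt N$ gives $\sum_i\min(Nv_i^2,\frac14)\ge\gamma^2N$. So at least $2\gamma^2N$ indices have $Nv_i^2\ge\gamma^2/2$. At least $\gamma^2N$ of them lie outside $J$ and have $Nv_i^2\le2/\gamma^2$. These satisfy $|hv_i|\le\frac12$, and (\ref{subvector}) follows.

\begin{proof}[Proof of Proposition \ref{prop:fourier}]
Take $c_0=\gamma/4$ and fix $\Theta$ with $\|\Theta\|\le e^{c_0N}$. It suffices to bound $\Psi=|\EE_Xe^{i\Tr\Theta S+i\Tr Z^\top X}|$ uniformly in $Z$. Partition the row indices of $X$ into a bounded number of blocks, each of size at most $\gamma^4(N-n)/4$, and let $J$ be one of them.

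We decouple as in \cite{CTV,V}. Write $X=X_1+X_2$, where $X_1$ consists of the rows in $J$. Let $\tilde X$ be the difference of two independent copies of $X_1$. The Cauchy--Schwarz inequality in $X_2$ gives
\[
\Psi^2\le\EE_{X_2}\big|\EE_{X_1}e^{i\Tr\Theta S+i\Tr Z^\top X}\big|^2\le\EE_{\tilde X}\big|\EE_{X_2}e^{-2i\Tr X_2^\top G\tilde X\Theta}\big| .
\]
The matrix $Z$ has disappeared from the bound.

Let $f_1,\dots,f_n$ be the columns of $2G\tilde X\Theta$, and let $\bar\zeta$ be the difference of two independent copies of $\zeta$. We have
\[
|\EE e^{i\zeta u}|^2=\EE\cos(\bar\zeta u)\le\exp\big(-8\,\EE\dist(\bar\zeta u/2\pi,\Z)^2\big),\qquad \PP(1\le|\bar\zeta|\le C)\ge c.
\]
Suppose that $\cG$ holds, that $\|\tilde X\|\le N$, and that every nonzero $f_b$ has an unstructured direction. Then $\|f_b\|\le2Ne^{2c_0N}$, so (\ref{subvector}) applies. It bounds the inner expectation by $\exp(-c\sum_b\min(\|f_b\|^2,N))$.

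Let $R_J$ be the conditional probability, given $A'$, that $\cG$ holds and one of the other two assumptions fails. The columns of $\tilde X\Theta$ are independent of $A'$. Theorem \ref{thm:cjms}, applied to the minor of $M$, therefore gives $\EE R_J\le Cne^{-cN}$. We have shown that on $\cG$
\[
\Psi^2\le\EE_{\tilde X}e^{-c\|G\tilde X\Theta\|_2^2}+e^{-cN}+R_J .
\]

Let $o_a$ be orthonormal eigenvectors of $\Theta$. Then
\[
\|G\tilde X\Theta\|_2^2\ge\sum_{(j,a):\,|\mu_j|\le|\theta_a|}\langle v_j,\tilde Xo_a\rangle^2 .
\]
The right side is a nonnegative quadratic form, of operator norm at most $1$, in independent centered sub-Gaussian variables. For such a form $q$ the Hanson--Wright inequality gives $\PP(q\le\EE q/2)\le2e^{-c\EE q}$, and hence
\begin{equation}\label{negexp}
\EE e^{-cq}\le3e^{-c'\EE q}.
\end{equation}
The means of these forms, summed over the blocks $J$, add up to $2\sum_a\cN'(|\theta_a|)$. Choosing the block with the largest mean, we obtain
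\[
\Psi\le Ce^{-c\sum_a\cN'(|\theta_a|)}+e^{-cN}+\sum_JR_J^{1/2}.
\]
By (\ref{defL}) the first exponential is at most $e^{-c\sum_a(|\theta_a|-L)_+}+e^{-c(N-L)}$. The last term has expectation at most $Ce^{-cN}$. Collecting the error terms into $R(\Theta)$ proves the proposition.
\end{proof}

\section{Proof of the upper bound in Theorem \ref{thm:main}}

\begin{proof}[Proof of (\ref{upper})]
Assume first that $n\le c_1\sqrt N$ and $e^{-c_1N}\le r\le n$, where $c_1<c_0/2$ is small.

We begin with a small ball estimate for $S$. If $w\ge0$ and $\mathcal C\subset\R^d$ is a cube of side $\delta$, then Esseen's inequality states that
\begin{equation}\label{esseen}
\EE_X[w;S\in\mathcal C]\le(C\delta)^d\int_{[-1/\delta,1/\delta]^d}\big|\EE_X[we^{i\Tr\Theta S}]\big|\,d\Theta .
\end{equation}
Let $\cK=\{s:\det(1+s^2)\le K^n\}$ for a constant $K$, and tile $\R^d$ by cubes of side $n^{-1/2}$. Each cube has diameter at most $n$ in the trace norm, and $\log\det(1+s^2)$ is $1$-Lipschitz in that norm. By (\ref{vol1}), the set $\cK$ meets at most $C^{n^2}$ of the cubes. Now use (\ref{esseen}) with $w=1$ and $\delta=rn^{-3/2}$, together with (\ref{fourier}) and (\ref{vol2}). On $\cG$ this gives
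\begin{equation}\label{condball}
\PP_X(nS/r\in\cK)\le\Big(\frac{Cr(L+n)}{n^2}\Big)^d+C^{n^2}\bar R .
\end{equation}
Here $\bar R$ is the average of $R$ over the cube of frequencies, so $\EE\bar R\le Ce^{-cN}$. The tail of $L$ gives $\EE(L+n)^d\le(Cn)^d$. Hence, if $c_1$ is small,
\begin{equation}\label{ball}
\PP(nS/r\in\cK,\ \cG)\le(Cr/n)^d+Ce^{-cN}.
\end{equation}

Next we choose $T$, using the Cauchy--Binet formula as in \cite{N}. We need the standard incompressibility estimate (\cite[Section 4]{V}, see also \cite[Section 2]{N}). There is an event $\mathcal V$ of probability at least $1-Ce^{-cN}$ on which every unit vector $v$ with $\|Av\|\le cN$ has norm at least $c$ after any $cN$ of its coordinates are deleted.

On $\cE_r\cap\mathcal V$, let $V$ be the $N\times n$ matrix formed by $n$ orthonormal eigenvectors with eigenvalues in $[-r,r]$. All but $cN$ of its rows have squared norm at most $Cn/N$. Let $I$ be the set of these rows. Then $V_I^\top V_I\ge c$, so
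\[
\sum_{T\subset I}(\det V_T)^2\ge c^n,\qquad (\det V_T)^2\le(Cn/N)^n\quad\text{for } T\subset I.
\]
Since $\binom Nn\le(eN/n)^n$, it follows that for a fraction at least $c^n$ of all sets $T$, the matrix $\tilde Q=Q/n=NV_TV_T^\top/n$ satisfies
\[
\Tr\tilde Q\le Cn,\qquad \det\tilde Q\ge c^n .
\]

Fix such a $T$. For a matrix $Y$ with singular values $s_a$, put $\Pi(Y)=\prod_a\max(1,s_a)=\max_{0\le l\le n}\|\wedge^lY\|$. This quantity is submultiplicative, and
\[
\Pi(\tilde Q^{-1})=\Pi(\tilde Q)/\det\tilde Q\le e^{\Tr\tilde Q}/\det\tilde Q\le C^n .
\]
In the notation of Lemma \ref{lem:avg} we have $nS(x)/r=2\tilde Q^{-1/2}W(x)\tilde Q^{-1/2}$. So if $K$ is a large constant, then $nS(x)/r\in\cK$ for three quarters of the $x\in[-r,r]$. The set of $x$ with $\|G(x)\|>e^{c_0N}$ has measure at most $2Ne^{-c_0N}\le r/2$. Showing the dependence on $T$, we conclude that
\begin{equation}\label{pointwise}
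\ind_{\cE_r\cap\mathcal V}\le C^n\binom Nn^{-1}\sum_T\frac1{2r}\int_{-r}^r\ind\big\{nS_T(x)/r\in\cK,\ \|G_T(x)\|\le e^{c_0N}\big\}\,dx .
\end{equation}
Take expectations and apply (\ref{ball}) at the energy $E+x/N$. This proves (\ref{upper}) in the range considered.

The case $r<e^{-c_1N}$ follows by monotonicity. If $r>n/C'$ for a large constant $C'$, then the bound is trivial. Finally, suppose that $N\ge n>n_1=\lfloor c_1\sqrt N\rfloor$ and $r\le n/C'$. Split $[-r,r]$ into $\lfloor n/n_1\rfloor$ equal intervals, each of half-length at most $2n_1/C'$. On $\cE_r$ one of them contains at least $n_1$ eigenvalues. The case already proved and a union bound give $\PP(\cE_r)\le N\big((2C/C')^{n_1^2/2}+Ce^{-cN}\big)\le Ce^{-cN}$.
\end{proof}

\section{Proof of the lower bound in Theorem \ref{thm:main}}

We compare $X$ with a Gaussian matrix at a polynomially small resolution. Proposition \ref{prop:fourier} then carries the comparison to an exponentially small resolution. The probabilities involved are of order $e^{-Cn^2}$ even at the coarse scale, so the errors have to be relative.

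\begin{proof}[Proof of (\ref{lower})]
By monotonicity we may assume that $r\le n$. Put $\eps=1/100$ and $\rho=N^{\eps/40}$. Assume that $n\le\rho$ and $n^2\log(n/r)\le c_1N$, with $c_1$ small. Set
\[
\ell=Kn,\qquad \delta=c_2r/n,\qquad \tau=\rho^{-16},\qquad \tau'=\delta/N,
\]
where $K$ is a large constant and $c_2=c_2(K)$ is small. Let $\phi_t$ be the centered Gaussian density on $\R^d$ with covariance $t^2I$. Let $C_0\ge2$ and $C_1$ be integers such that, for every $n$, the singular values of a $C_0n\times n$ standard Gaussian matrix lie in $[2\sqrt n,(C_1-1)\sqrt n]$ with probability at least $0.9$.

\medskip\noindent\emph{Step 1: choice of the minor.}
With probability at least $1/2$ the pair $(A',M_{TT})$ has the following properties.
\begin{enumerate}[(a)]
\item $\max_j\|v_j\|_\infty\le N^{-1/2+\eps}$, \ $\sum_j|\mu_j|^{-1}\le N^\eps$, \ $\|M_{TT}\|\le\sqrt N$, and $L\le\rho^2$.
\item Each of $[-\ell,0)$, $(0,\ell]$ and $(\ell,2\ell]$ contains at least $C_0n$ of the $\mu_j$.
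\item $\sum_{|\mu_j|\le\ell}\log(e\ell/|\mu_j|)\le Cn$, \ $|\sum_{|\mu_j|>\ell}\mu_j^{-1}|\le C$, and $\sum_{|\mu_j|>\ell}\mu_j^{-2}\le C/n$.
\item $\int R(\Theta)e^{-\tau'^2\|\Theta\|_2^2/2}d\Theta\le e^{-\sqrt N}$.
\end{enumerate}
The first bound in (a) is eigenvector delocalization, which holds with probability $1-o(1)$ \cite{EYY}. Property (b) and the last two bounds in (c) follow from (\ref{count}), Lemma \ref{lem:local} and interlacing. For (b) we use them at the midpoints of the three intervals.

Summing (\ref{upper}) for the minor over the number of eigenvalues gives $\EE\cN'(t)\le Ct+Ce^{-cN}$ for $t\le\ell$. So $\min_j|\mu_j|\ge N^{-\eps/2}$ with probability $1-o(1)$. Markov's inequality then gives the first bound in (c), and the second bound in (a) follows with (\ref{count}). Finally, the integral in (d) has expectation at most $Ce^{-cN}(C/\tau')^d\le e^{-cN/2}$ if $c_1$ is small.

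In Steps 2--4 we fix such a pair. Note that $\cG$ holds.

\medskip\noindent\emph{Step 2: a weight, and the Gaussian case.}
Let $J$ be a set of $C_0n$ indices with $\mu_j\in(\ell,2\ell]$, and let $\xi_J$ be the matrix with rows $\xi_j$, $j\in J$. Let $\mathcal Y$ be the set of $C_0n\times n$ matrices with singular values in $[\sqrt n,C_1\sqrt n]$. Let $Y$ be an independent standard Gaussian matrix of this size. Define $w=w_1w_2$, where
\[
w_1=\exp\Big(-\frac12\sum_{|\mu_j|\le\ell}\Big(\frac{\ell}{|\mu_j|}-1\Big)|\xi_j|^2\Big),\qquad w_2=\PP_Y\big(\xi_J+\rho^{-2}Y\in\mathcal Y\big).
\]
Then $0<w\le1$. The function $w_2$ is an integral over $\mathcal Y$ of Gaussian weights, so $\|w\|_*\le\vol(\mathcal Y)\rho^{2C_0n^2}\le e^{\rho^3}$.

Suppose for the moment that $X$ is standard Gaussian. Let $p_0$ be the density of $S$ under the measure weighted by $w$. The $\xi_j$ are now independent standard Gaussian vectors. The factor $w_1$ changes the variance of $\xi_j$ to $|\mu_j|/\ell$ for $|\mu_j|\le\ell$. Its total mass is $\prod(|\mu_j|/\ell)^{n/2}\ge e^{-Cn^2}$, by (c). These indices therefore contribute $(W_--W_+)/\ell$ to $S$, where $W_\pm$ are independent Wishart matrices, independent of the other terms and of $w_2$. By (b), each has $q\ge n+1$ degrees of freedom.

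The Wishart density $f(s)\propto(\det s)^{(q-n-1)/2}e^{-\Tr s/2}\ind\{s>0\}$ satisfies $f(s+a)\ge e^{-\Tr a/2}f(s)$ for $a\ge0$. Split a shift into its positive and negative parts, and absorb one part in $W_-$ and the other in $W_+$. This gives
\begin{equation}\label{flat}
p_0(s')\ge e^{-\ell\|s-s'\|_1/2}\,p_0(s)\qquad\text{for all } s,s'.
\end{equation}

By (a), (c) and Chebyshev's inequality, $\|S\|_1\le Cn$ with probability at least $0.9$ under the normalized measure weighted by $w_1$. Under the same measure $w_2\ge1/2$ with probability at least $0.9$. So $p_0$ has mass at least $e^{-Cn^2}$ on $\{\|s\|_1\le Cn\}$. By (\ref{vol1}) and (\ref{flat}),
\begin{equation}\label{p0}
p_0(s)\ge e^{-Cn^2}n^{d/2}\qquad\text{for } \|s\|\le3 .
\end{equation}

\medskip\noindent\emph{Step 3: comparison at resolution $\tau$.}
Return to the original law of $X$. We claim that for $\|s\|\le3$
\begin{equation}\label{lindeberg}
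\EE_X[w\,\phi_\tau(S-s)]=\big(1+O(N^{-1/4})\big)(p_0*\phi_\tau)(s)+O(e^{-\rho^4}).
\end{equation}
Put $\Phi=w\phi_\tau(S-s)$, so that $\Phi\le e^{\rho^3}$. Suppose that all coordinates of all the $\xi_j$ are at most $2N^\eps$ in absolute value. Then (a) gives
\[
|S_{ab}|\le CN^{3\eps},\qquad |(GX)_{ia}|\le CN^{-1/2+3\eps},\qquad |G_{ii}|\le N^{-1+3\eps}.
\]
Let $\partial$ be the derivative with respect to an entry $X_{ia}$. We have $|\partial\xi_j|\le N^{-1/2+\eps}$ and $n\tau^{-2}\le N^\eps$. Differentiating the three factors of $\Phi$ (under the integral over $\mathcal Y$ in the case of $w_2$) gives
\[
|\partial^l\Phi|\le CN^{-l(1/2-7\eps)}\Phi,\qquad l=1,2,3 .
\]

Now replace the entries of $X$ by Gaussian variables one at a time. At each step, outside an event of probability $e^{-N^\eps}$, the entry being replaced is at most $N^\eps$ in absolute value, and the derivative bounds hold as it ranges over $[-N^\eps,N^\eps]$. In particular $\Phi$ changes by a bounded factor over this range. The first two moments agree. Taylor's formula therefore shows that the step multiplies $\EE_X\Phi$ by $1+O(N^{-3/2+21\eps})$, up to an additive error $O(e^{\rho^3-N^\eps/2})$. There are at most $nN$ steps, and (\ref{lindeberg}) follows.

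\medskip\noindent\emph{Step 4: passing to resolution $\tau'$.}
Let $\psi(\Theta)=\EE_X[we^{i\Tr\Theta S}]$, and define the real function
\[
p(s)=(2\pi)^{-d}\int_{\|\Theta\|_2\le\rho^5}\psi(\Theta)e^{-i\Tr\Theta s}\,d\Theta .
\]
For $\|\Theta\|_2>\rho^5$ we have $\sum_a(|\theta_a|-L)_+\ge\|\Theta\|_2/2$. So Fourier inversion, (\ref{fourier}) and (d) give, uniformly in $s$,
\begin{equation}\label{band}
\EE_X[w\,\phi_t(S-s)]=(p*\phi_t)(s)+O(e^{-\rho^4})\qquad\text{for } t\in\{\tau,\tau'\}.
\end{equation}

Fix $s_0$ with $\|s_0\|\le2$, and let $\mathcal B$ be the Euclidean ball of radius $\rho^{-2}$ around $s_0$. By (\ref{flat}), (\ref{p0}), (\ref{lindeberg}) and (\ref{band}), we have $p*\phi_\tau=(1+o(1))p_0(s_0)$ uniformly on $\mathcal B$. Let $F$ be the Taylor polynomial of $p$ at $s_0$ of degree less than $k=\lceil\rho^6\rceil$. The definition of $p$ gives
\[
|p|\le e^{\rho^3},\qquad |p(s)-F(s)|\le e^{\rho^3}(\rho^5\|s-s_0\|_2)^k/k!\qquad\text{for all } s.
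\]
Hence $F*\phi_\tau=p*\phi_\tau+O(e^{-\rho^4})$ on $\mathcal B$.

The Markov inequality for a Euclidean ball \cite{K} states that $\sup_{\mathcal B}|\nabla P|\le k^2\rho^2\sup_{\mathcal B}|P|$ for every real polynomial $P$ of degree at most $k$. On such polynomials, with the supremum norm on $\mathcal B$, the operator $\tau^2\Delta$ thus has norm at most $\tau^2dk^4\rho^4=o(1)$. Since $F=e^{-\tau^2\Delta/2}(F*\phi_\tau)$, we conclude that
\[
p(s_0)=F(s_0)=(1+o(1))p_0(s_0)\ge e^{-Cn^2}n^{d/2}.
\]

Now use (\ref{band}) with $t=\tau'$, and integrate over $\|s\|\le\delta/2$. The density $\phi_{\tau'}$ has mass at most $e^{-N}$ outside the ball of radius $\delta/2$. We obtain
\begin{equation}\label{weighted}
\EE_X[w;\|S\|\le\delta]\ge e^{-Cn^2}n^{d/2}\vol\{\|s\|\le\delta/2\}-e^{-N}\ge(c\delta)^d .
\end{equation}

\medskip\noindent\emph{Step 5: counting eigenvalues.}
If $s_{\min}(\xi_J)<\sqrt n/2$, then $w\le w_2\le e^{-c\rho^4}$. Integrate (\ref{weighted}) over the pairs of Step 1, and use (\ref{ball}) to bound $\PP(\|S\|\le\delta,\cG)$. This shows that with probability at least
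\[
\tfrac12(c\delta)^d-e^{-c\rho^4}\big((C\delta)^d+Ce^{-cN}\big)\ge(c'r/n)^d
\]
the pair is as in Step 1, $\|S\|\le\delta$, and $s_{\min}(\xi_J)\ge\sqrt n/2$. It remains to check that $\cE_r$ holds on this event.

Choose $x\in[r/2,r]$ so that $\pm x$ are not eigenvalues of $A$ or $A'$. By (\ref{defS}),
\[
S(\pm x)=S\mp x\Big(\frac1N+\sum_j\frac{\xi_j\xi_j^\top}{\mu_j(\mu_j\mp x)}\Big).
\]
The terms with $j\in J$ add up to at least $n/(32\ell^2)$, which exceeds $\delta/x$ if $c_2$ is small. Let $n_+$ and $n_-$ be the numbers of $\mu_j$ in $(0,x)$ and $(-x,0)$. Only $n_\pm$ terms of the sum have a negative coefficient. So $S(x)$ has at least $n-n_+$ negative eigenvalues, and $S(-x)$ has at most $n_-$.

The number of negative eigenvalues of $A-y$ is that of $A'-y$ plus that of $S(y)$. Hence $A$ has at least $(n_++n_-)+(n-n_+)-n_-=n$ eigenvalues in $(-x,x)$.
\end{proof}

\section{Proof of Theorem \ref{thm:exact}}

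We show that $r^{-d}\PP(\cE_r)$ has a limit that does not depend on how fast $r$ tends to $0$. Letting $r$ tend to $0$ slowly then identifies the limit.

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Constants may now depend on $n$, except for the $c$ in the terms $e^{-cN}$. We call a sequence $r=r_N\to0$ \emph{admissible} if $r\ge e^{-c_1N/n^2}$. Here $c_1$ is so small that $N^Ce^{-cN}=o(r^d)$.

For a weight with $\|w\|_*\le1$ and for $\|\Theta\|\le e^{c_0N}$, Proposition \ref{prop:fourier} gives
\begin{equation}\label{dom}
\big|\EE[we^{i\Tr\Theta S};\cG]\big|\le Ce^{-c\|\Theta\|}+Ce^{-cN}.
\end{equation}
If $w\ge0$, the left side is also at most $\EE w$. Esseen's inequality therefore gives,\begin{equation}\label{wball}
\EE[w;\cG,\ \|S-s\|\le\delta]\le C\delta^d(\EE w)^{1/2}+Ce^{-cN}
\end{equation}
for all $s$ and all $\delta\ge e^{-c_0N/2}$.

On $\cE_r$, define $Q$ as in Lemma \ref{lem:avg} from the $n$ eigenvalues closest to $0$. In case of ties the eigenvectors are chosen uniformly at random. If $Q\ge b$ with $0<b\le1$, then for half of the $x\in[-r,r]$ we have both $\|S(x)\|\le Cr/b$ and $\|G(x)\|\le e^{c_0N}$. Averaging (\ref{wball}) over $x$, we get
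\begin{equation}\label{wover}
\EE[w;\cE_r,\ Q\ge b]\le C(r/b)^d(\EE w)^{1/2}+Ce^{-cN}.
\end{equation}
By the Cauchy--Binet formula, $\det Q/N^n$ sums to $1$ over the sets $T$. So by symmetry
\begin{equation}\label{CB}
\PP(\cE_r)=\frac{1+o(1)}{n!}\,\EE[\det Q;\cE_r].
\end{equation}

\medskip\noindent\emph{Step 1: truncation.}
By (\ref{upper}), the event $\det Q\le a$ contributes at most $Car^d$ to (\ref{CB}). Fix $a\in(0,1)$, and consider the event that $\det Q>a$ and $K\le\|Q\|\le2K$, where $1\le K\le N$. On it $Q\ge a(2K)^{1-n}$.

Put $B_1=X^\top(A'^2+1)^{-1}X$. For $r\le1$, formula (\ref{schur}) gives
\[
Q/2\le\im\big(S(i)^{-1}\big)\le(-\im S(i))^{-1},\qquad -\im S(i)\ge B_1 .
\]
Thus $B_1\le2Q^{-1}$. So $\|B_1\|\le C_aK^{n-1}$, and $B_1$ has an eigenvalue that is at most $2/K$. In a fixed $K^{-n/2}$-net of the unit sphere there is then a vector $y$ with $y^\top B_1y\le C_a/K$.

The weight $w_y=e^{-Ky^\top B_1y}$ has norm $1$, and $Ky^\top B_1y\ge\frac12\sum_{|\mu_j|\le\sqrt K}\langle v_j,Xy\rangle^2$. By (\ref{negexp}) and (\ref{defL}) we have $\EE w_y\le Ce^{-c\sqrt K}$. Summing (\ref{wover}) over the net, we see that the event contributes at most $C_aK^C(r^de^{-c\sqrt K}+e^{-cN})$ to (\ref{CB}). Now sum over dyadic $K$, and recall that $\|Q\|\le N$. We conclude that
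\begin{equation}\label{trunc}
\lim_{K\to\infty}\limsup_{N\to\infty}\,r^{-d}\,\EE\big[\det Q;\ \cE_r,\ \text{not } K^{-1}\le Q\le K\big]=0 .
\end{equation}

Let $\cD$ be the event $\min_j|\mu_j|>\sqrt r$. Then $\cD\subset\cG$, and $\PP(\cD^c)\to0$ by (\ref{upper}). Applying (\ref{wover}) with $w=\ind_{\cD^c}$ shows that, for fixed $K$, the event $\cD^c\cap\{K^{-1}\le Q\le K\}$ contributes $o(r^d)$ to (\ref{CB}).

\medskip\noindent\emph{Step 2: linearization.}
Put $B(x,y)=1/N+X^\top G(x)G(y)X$ and $B=B(0,0)$, so that $S(x)=S-xB(0,x)$. On $\cD$, for $|x|,|y|\le r$, we have $B(x,y)=B^{1/2}(1+O(\sqrt r))B^{1/2}$. By the inertia formula used at the end of the previous section, on $\cD$ the event $\cE_r$ is the event $S(r)\le0\le S(-r)$. It therefore lies between two events of the form
\[
-(1\pm C\sqrt r)B\le S/r\le(1\pm C\sqrt r)B .
\]
On $\cE_r\cap\cD$ the interval contains exactly $n$ eigenvalues. The eigenvalue equations give $S(x_k)g_k=0$ and $g_k^\top B(x_k,x_l)g_l=\langle u_k,u_l\rangle$. Hence
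\begin{equation}\label{lin}
g^\top Bg=1+O(\sqrt r),\qquad g^\top Sg=\operatorname{diag}(x_k)+O(r^{3/2}).
\end{equation}
In particular, $Q^{-1}=B^{1/2}(1+O(\sqrt r))B^{1/2}$, and the numbers $x_k/r$ are within $O(\sqrt r)$ of the eigenvalues of $B^{-1/2}(S/r)B^{-1/2}$.

\medskip\noindent\emph{Step 3: a local limit theorem.}
By (\ref{upper}), (\ref{count}) and Lemma \ref{lem:local}, the variables $\sum_j\mu_j^{-1}$ and $\sum_j\mu_j^{-2}$ are tight. So $(S,B)$ is tight. Pass to a subsequence along which it converges in law to a pair $(S_\infty,B_\infty)$. For an admissible sequence, let $\nu_N$ be $r^{-d}$ times the law of $(S/r,B)$ restricted to $\cD$.

Let $\Xi\ge0$, and let $f$ be a function whose Fourier transform $\hat f$ is smooth and compactly supported. The weight $e^{-\Tr\Xi B}$ has norm at most $1$. By (\ref{dom}) and dominated convergence,
\begin{align*}
\int f(s)e^{-\Tr\Xi b}\,\nu_N(ds,db)&=(2\pi)^{-d}\int\hat f(r\Theta)\,\EE[e^{i\Tr\Theta S-\Tr\Xi B};\cD]\,d\Theta\\
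&\longrightarrow\Big(\int f\Big)(2\pi)^{-d}\int\EE e^{i\Tr\Theta S_\infty-\Tr\Xi B_\infty}\,d\Theta .
\end{align*}
By (\ref{wball}), the $\nu_N$-mass of $\{\|s-s_0\|\le1\}$ is bounded uniformly in $N$ and $s_0$. So the convergence extends to continuous compactly supported $f$. By uniqueness for Laplace transforms, $\nu_N$ converges vaguely to a product $ds\,\pi(db)$. The measure $\pi$ is determined by $(S_\infty,B_\infty)$, and so it is the same for all admissible sequences.

The boundary of $\{-b\le s\le b\}$ is a null set for this product. Insert a continuous cutoff in $Q^{-1}$ into (\ref{CB}), apply Step 2, and remove the cutoff using Step 1. This gives
\begin{equation}\label{limit}
r^{-d}\PP(\cE_r)\longrightarrow\chi:=\frac1{n!}\int_{b>0}\frac{\ind\{-b\le s\le b\}}{\det b}\,ds\,\pi(db).
\end{equation}
By Theorem \ref{thm:main} we have $0<\chi<\infty$.

We can also insert a bounded continuous symmetric function of the $x_k/r$. By (\ref{lin}) and the substitution $s\mapsto b^{1/2}sb^{1/2}$, these points converge conditionally in law to the eigenvalues of a uniform random element of $\{\|s\|\le1\}$. Their density is proportional to $\prod_{i<j}|y_i-y_j|$. This proves the second statement of the theorem.

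\medskip\noindent\emph{Step 4: identification of the limit.}
Let $P(r)=\PP(N_1(\lambda)\ge n)$, where $\lambda=2r\sqrt{4-E^2}$. This function is positive, continuous and nondecreasing. By \cite{BEYY} we have $\PP(\cE_r)\to P(r)$ for fixed $r$, and by monotonicity the convergence is uniform on compact subsets of $(0,\infty)$.

Given any sequence $r_k\to0$, choose $N_k$ in our subsequence so large that $r_k$ is admissible at size $N_k$ and $\PP(\cE_{r_k})/P(r_k)\to1$. Then (\ref{limit}) shows that $P(r)\sim\chi r^d$ as $r\to0$. In particular $\chi$ does not depend on the subsequence, and $\PP(\cE_r)/P(r)\to1$ for every admissible sequence. Together with the uniform convergence on compact sets, this proves the first statement.
\end{proof}

\section{Proof of Theorem \ref{thm:gaps}}

A union bound over the possible positions of $\lambda_i$ would lose a factor that grows with $N$. To avoid it we use that, by interlacing, the position of $\lambda_i$ is almost determined by a minor. We also use the asymptotics of the mean of a bulk eigenvalue due to Landon and Sosoe \cite{LS}. They give $\EE\lambda_j=\gamma_j+O(1/N)$ uniformly in the bulk, where the $\gamma_j$ are the quantiles of the semicircle law. Thus
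\begin{equation}\label{meangap}
\EE(\lambda_b-\lambda_a)\le C(b-a)/N\qquad\text{for } \kappa N/2\le a<b\le(1-\kappa/2)N .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:gaps}]
Put $n=k+1$ and $r=\eps$, and let constants depend on $k$. We may assume that $e^{-c_1N}\le r\le1$ with $c_1$ small. By the semicircle law and the bounded differences inequality for the rows, $\lambda_i$ lies in a fixed compact subinterval of $(-2,2)$ outside an event of probability $Ce^{-cN}$. The integrals below run over a slightly larger such interval.

If $\lambda_{i+k}-\lambda_i\le r/N$, then $\cE_r$ holds at every energy $E\in[\lambda_i,\lambda_i+r/N]$. Therefore
\[
\PP(\lambda_{i+k}-\lambda_i\le r/N)\le\frac Nr\int\PP\big(\cE_r\text{ holds at } E,\ |\lambda_i-E|\le r/N\big)\,dE+Ce^{-cN}.
\]
For $q\ge0$, let $\mathcal I_q(E)$ be the event $\lambda_{i-n-q}-2/N\le E\le\lambda_{i+n+q}+2/N$.

Apply (\ref{pointwise}) to the integrand, and put $E'=E+x/N$. If $|\lambda_i-E|\le r/N$, then by interlacing
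\[
\lambda_{i-n}(H^T)-2/N\le E'\le\lambda_i(H^T)+2/N .
\]
This event is determined by the minor $H^T$, and it is contained in $\mathcal I_0(E')$. So (\ref{condball}) and (\ref{defL}) give
\begin{equation}\label{gapint}
\PP(\lambda_{i+k}-\lambda_i\le r/N)\le CNr^{d-1}\int\EE\big[t_*(E)^d;\mathcal I_0(E)\big]\,dE+Ce^{-cN}.
\end{equation}

We now return to the proof of Lemma \ref{lem:local}, with $\delta<\kappa/4$ and $q=\lfloor\delta t\rfloor$. Multiply the term of (\ref{Sigma}) with $\{i_1,\dots,i_q\}=U$ by the indicator of
\[
\lambda_{i-n-q}(H^U)-2/N\le E\le\lambda_{i+n}(H^U)+2/N .
\]
This event contains $\mathcal I_0(E)$ and is contained in $\mathcal I_q(E)$. It is determined by $H^U$, so it passes through all the conditional expectations in that proof. Hence
\[
\PP(t_*=t,\ \mathcal I_0(E))\le Ce^{-ct^2}\PP(\mathcal I_q(E)).
\]
For bounded $t$ this inequality is trivial. By (\ref{meangap}) we have $\int\PP(\mathcal I_q(E))\,dE\le Ct/N$. Summing over dyadic $t$ shows that the integral in (\ref{gapint}) is at most $C/N$. Since $d-1=k(k+3)/2$, the theorem follows.
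\end{proof}

\end{document}
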